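\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\begin{document}

\title[Continued fractions and integer bases]
{Low complexity continued fractions, integer bases and algebraic independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Sturmian continued fractions, Thue--Morse continued fractions and
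several other classical families have superlinear block complexity in every
integer base, and are algebraically independent of every irrational automatic
number. We also prove a theorem of Cobham type comparing continued fractions
with expansions in integer bases.
\end{abstract}

\maketitle

\section{Introduction}

An irrational number has a continued fraction and an expansion in each integer
base $b\geq 2$. Can both be simple? They can: Kmo\v{s}ek and Shallit found that
$\sum_n b^{-2^n}$ has bounded partial quotients, and these, like its digits, form
a $2$-automatic sequence (see \cite{Sh,AS}). But for the Fibonacci and
Thue--Morse continued fractions
$$
[0;1,2,1,1,2,1,2,1,\ldots]\quad\mbox{and}\quad [0;1,2,2,1,2,1,1,2,\ldots]
$$
one expects digits without any structure. To our knowledge, it has not even been
shown that their decimal expansions are not automatic.

Let $p(n,\xi,b)$ be the number of distinct blocks of $n$ digits in the base $b$
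expansion of $\xi$. Two kinds of lower bounds are available for such numbers.
Bugeaud and Kim \cite{BK1,BK2} obtain bounds from the irrationality exponent.
These apply whenever the partial quotients are bounded, but they are linear in
$n$. Adamczewski and Bugeaud \cite{AB3} show that an irrational number with
$p(n,\xi,b)=O(n)$ is a Liouville number, an $S$-number or a $T$-number in
Mahler's classification. This rules out the continued fractions that are
extremely well approximated by quadratic numbers, such as the Sturmian ones whose
slope has unbounded partial quotients. It does not rule out the two numbers above,
which are themselves $S$- or $T$-numbers \cite{AB2,Bu2}. Our main result covers
them.

\begin{theo}
\label{main}
Let $\ba=a_1a_2\cdots$ be one of the following words, written with distinct
positive integers as letters:
\begin{enumerate}
\item a Sturmian word or, more generally, an Arnoux--Rauzy word;
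\item a linearly recurrent dendric word on at least two letters;
\item the Thue--Morse word, the period-doubling word or the Baum--Sweet word.
\end{enumerate}
Let $\xi=[0;a_1,a_2,\ldots]$. Then, for every integer $b\geq 2$,
$$
\limsup_{n\to\infty}\frac{p(n,\xi,b)}{n}=+\infty .
$$
Moreover, if $\eta$ is an irrational number which is not a Liouville number and
satisfies $p(n,\eta,b)=O(n)$ for some $b$, then $\xi$ and $\eta$ are algebraically
independent.
\end{theo}

Every irrational automatic number can serve as $\eta$. For instance, the
Thue--Morse continued fraction and the Thue--Morse constant $0.01101001\ldots$,
read in any base, are algebraically independent.

The example of Kmo\v{s}ek and Shallit shows that Theorem \ref{main} cannot hold
for all automatic continued fractions, and we do not classify the exceptions. Our
second result applies to all automatic and all primitive substitutive words. It
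says that the two expansions can be related only if their growth rates are.

\begin{theo}
\label{cobham}
Let $\alpha,\beta>1$ be multiplicatively independent. Suppose that the partial
quotients of $\xi=[0;a_1,a_2,\ldots]$ form an aperiodic $\alpha$-substitutive
word, and that $\eta$ is an irrational number whose expansion in some integer
base is $\beta$-substitutive. Then $\xi$ and $\eta$ are algebraically independent.
Furthermore, no irrational number has both an $\alpha$-substitutive continued
fraction and a $\beta$-substitutive expansion in an integer base.
\end{theo}

Questions of this kind go back to Cobham \cite{Co}, who proved that a sequence
which is automatic in two multiplicatively independent bases is eventually
periodic. Durand \cite{Du} extended this to substitutions. For real numbers,
Adamczewski and Bugeaud \cite{AB1} proved that the digits of an algebraic
irrational have superlinear complexity, and Bugeaud \cite{Bu3} proved the same for
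the partial quotients of an algebraic number of degree at least three. Two integer
bases were compared by Bugeaud and Kim \cite{BK1} for Sturmian expansions, and by
Adamczewski and Faverjon \cite{AF2} for automatic ones. The latter also prove that
a $k$-automatic and an $l$-automatic irrational number are algebraically
independent when $k$ and $l$ are multiplicatively independent. Their theory
concerns linear Mahler systems over monomial maps, whereas the matrices of a
substitutive continued fraction follow a polynomial recursion. Our auxiliary
construction (Lemma \ref{differentiate}) is adapted from their version of Mahler's
method \cite{AF1,AF2}, but uses no functional equation.

\medskip

Section \ref{definitions} collects definitions and the known results we use.
In Section \ref{relations} we cut both expansions into long blocks and show that
an algebraic relation between $\xi$ and $\eta$ can be differentiated with respect
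to the values of these blocks. It follows that, at every scale, a large power of
$b$ is a root of one of finitely many polynomials in the entries of the continued
fraction matrices (Proposition \ref{principal}). In Section \ref{proofmain} we
show that this is impossible for the words of Theorem \ref{main}, by looking at a
prime factor of $b$. In Section \ref{proofcobham} we deduce Theorem \ref{cobham}.

\section{Definitions and background}
\label{definitions}

\subsection{Words and substitutions}
All alphabets are finite. An infinite word $\bx$ is {\em aperiodic} if it is not
eventually periodic. It has {\em linear complexity} if the number $p(n)$ of its
factors of length $n$ is $O(n)$. A factor is {\em right special} if it can be
followed by two different letters, and {\em left special} if it can be preceded by
two different letters. The {\em Diophantine exponent} of $\bx$ is the supremum of
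the numbers $\rho$ for which $\bx$ has arbitrarily long prefixes $UV^s$, with
$s\geq1$ rational, such that $|UV^s|\geq\rho|UV|$.

In this paper a word is {\em $\alpha$-substitutive} if it is the image, under a
letter-to-letter map, of a fixed point of a substitution $\sigma$ which either has
constant length $\alpha\geq2$ or is primitive with Perron eigenvalue $\alpha>1$.
The first case gives the {\em $\alpha$-automatic} words. In both cases
$|\sigma^n(c)|\asymp\alpha^n$ for every letter $c$, and the word has linear
complexity \cite{AS}.

The {\em Thue--Morse} and {\em period-doubling} words are the fixed points
starting with $0$ of $0\mapsto01$, $1\mapsto10$ and of $0\mapsto01$,
$1\mapsto00$. The {\em Baum--Sweet} word is obtained from the fixed point starting
with $0$ of $0\mapsto01$, $1\mapsto21$, $2\mapsto13$, $3\mapsto33$ by sending
$0,1$ to one letter and $2,3$ to another.

A {\em return word} to a factor $U$ of $\bx$ is the word read from the beginning
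of an occurrence of $U$ up to the beginning of the next one. The word $\bx$ is
{\em linearly recurrent} if every factor $U$ occurs infinitely often and its
return words have length at most $L|U|$, with $L$ independent of $U$.
Letter-to-letter images of fixed points of primitive substitutions have this
property. If $\bx$ is linearly recurrent and aperiodic, the return words to $U$
have length at least $|U|/L$, and the exponents of the powers occurring in $\bx$
are bounded \cite{DHS}. In particular its Diophantine exponent is finite.

A recurrent word is {\em dendric} if, for each factor $U$, the pairs of letters
$(c,c')$ such that $cUc'$ is a factor are the edges of a bipartite tree. A dendric
word on $r$ letters has $p(n)=(r-1)n+1$. Natural codings of interval exchanges
satisfying Keane's condition are examples. By the Return Theorem of \cite{BDD},
in a uniformly recurrent dendric word the return words to any factor form a basis
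of the free group on the alphabet.

An {\em Arnoux--Rauzy} word on $r\geq2$ letters is a recurrent word with exactly
one right special and one left special factor of each length, each having $r$
extensions. It also has $p(n)=(r-1)n+1$, and for $r=2$ these are the
{\em Sturmian} words. Let $L_i$ and $R_i$ be the substitutions which fix the letter
$i$ and send each $j\neq i$ to $ij$ and to $ji$ respectively. By \cite{JP}, for
every Arnoux--Rauzy word $\bx$ there are letters $i_n$, substitutions
$\varphi_n\in\{L_{i_n},R_{i_n}\}$ and words $\bx^{(n)}$ such that
\begin{equation}
\label{directive}
\bx=\varphi_1\cdots\varphi_n(\bx^{(n)})\quad\mbox{for all }n\geq1,
\end{equation}
and each letter occurs infinitely often in $(i_n)$.

\subsection{Real numbers}
We use three known results.

\begin{itemize}
\item[(A)] If the partial quotients of $\xi$ form an aperiodic word of linear
complexity, then $\xi$ is transcendental \cite{Bu3}.
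\item[(B)] Let $\eta$ be irrational with $p(n,\eta,b)=O(n)$. If the Diophantine
exponent of its expansion is infinite, $\eta$ is a Liouville number. Otherwise
$\eta$ is an $S$- or $T$-number, and this is the case if the expansion is
automatic \cite{AB3}.
\item[(C)] Two algebraically dependent transcendental numbers lie in the same one
of Mahler's classes $S$, $T$, $U$ (see \cite[Chapter 3]{Bu1}).
\end{itemize}

By (B), an irrational number with a $\beta$-substitutive expansion is
transcendental and is not a Liouville number.

\subsection{Towers}
For a word $U=c_1\cdots c_k$ of positive integers, put
$$
M(U)=\begin{pmatrix}0&1\\1&c_1\end{pmatrix}\cdots
\begin{pmatrix}0&1\\1&c_k\end{pmatrix}.
$$
This matrix has determinant $\pm1$, and the associated M\"obius map is
$x\mapsto[0;c_1,\ldots,c_{k-1},c_k+x]$.

Let $\ba$ be an infinite word on a finite set of positive integers. A {\em tower}
for $\ba$ consists of positive integers $h_n\to\infty$ and words
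$U_{n,1},\ldots,U_{n,r}$ on a fixed finite set of positive integers, called the
{\em blocks of level $n$}, such that $\ba$ is a concatenation of blocks of level
$n$ and
$$
h_n/C\leq|U_{n,j}|\leq Ch_n .
$$
Here $r$ and $C$ do not depend on $n$. We denote by $t_n\in\ZZ^{4r}$ the list of
the entries of $M(U_{n,1}),\ldots,M(U_{n,r})$. These entries are at most
$\exp(O(h_n))$.

\subsection{A valued field}
\label{field}
Fix $b\geq2$, a sequence $h_n\to\infty$ of positive integers and a non-principal
ultrafilter $\U$ on $\NN$. ``Almost all $n$'' and all limits in $n$ refer to $\U$,
and sequences which agree for almost all $n$ are identified. On the ring of real
sequences $x=(x_n)$ with $|x_n|\leq b^{O(h_n)}$, put
$$
v(x)=\lim\frac{-\log_b|x_n|}{h_n}\in\RR\cup\{\infty\}.
$$
The sequences with $v(x)=\infty$ form a maximal ideal, and $v$ is a
non-archimedean valuation on the quotient field. This is a version of Robinson's
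asymptotic field \cite{LR}. Let $\Omega$ be its completion and $\OO$ the valuation
ring of $\Omega$. Constant sequences embed $\RR$ in $\Omega$, and $v$ is trivial on
$\RR$.

Let $\Z\subset\Omega$ be the ring of rational multiples of classes of integer
sequences, and let $\FF$ be its field of fractions. An integer sequence is zero in
$\Omega$ only if almost all its terms are zero, and
\begin{equation}
\label{liouville}
v(x)\leq0\quad\mbox{for all }x\in\Z\setminus\{0\}.
\end{equation}
If an irrational real number $\eta$ belongs to $\FF$, there are rationals $r_n$
with denominators at most $b^{O(h_n)}$ such that, for every $D$,
$|\eta-r_n|\leq b^{-Dh_n}$ for almost all $n$. Thus
\begin{equation}
\label{notinF}
\eta\notin\FF\quad\mbox{if $\eta$ is irrational and is not a Liouville number.}
\end{equation}

An {\em exponent} is an integer sequence $\gamma=(\gamma_n)$ for which
$\wt\gamma=\lim\gamma_n/h_n$ is finite. The exponents form a totally ordered
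group. We write $z^\gamma\in\FF$ for the class of $(b^{-\gamma_n})$. Then
$v(z^\gamma)=\wt\gamma$, and $z^{\gamma}\in\Z$ when $\gamma\leq0$.

\section{Algebraic relations}
\label{relations}

\subsection{Sparse expansions}
A {\em sparse expansion} of $\eta$ in base $b$, at scale $h$ and with constant $C$,
is a series
$$
\eta=\sum_{i\geq1}W_i\,b^{-m_i},
$$
where $0=m_1<m_2<\cdots$ are integers, such that:
\begin{itemize}
\item[(S1)] the $W_i$ take at most $C$ values, which are rational numbers of
absolute value at most $C$ and denominator at most $b^{Ch}$;
\item[(S2)] the {\em steps} $m_{i+1}-m_i$ are at least $h/C$ and, for each
$D\geq2$, they take at most $C\log D$ values in $[0,Dh]$.
\end{itemize}
Long steps are needed to account for long periodic stretches of digits.

\begin{lemma}
\label{sparse}
Let $\eta\in(0,1)$ be irrational with $p(n,\eta,b)\leq\kappa n$ for all $n\geq1$.
Then $\eta$ has a sparse expansion at every integer scale $h\geq2$, with a
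constant that depends only on $\kappa$ and $b$.
\end{lemma}

\begin{proof}
Write $\eta=\sum_{j\geq0}d_jb^{-j-1}$ and $\bd=d_0d_1\cdots$. Implied constants
depend only on $\kappa$ and $b$. We start with the usual cutting of $\bd$ at its
special factors. There is $k\in[h,2h)$ with $p(k+1)-p(k)\leq2\kappa$, so $\bd$ has
at most $2\kappa$ right special factors of length $k$. Let $x_1<x_2<\cdots$ be the
positions where they begin. Since $\bd$ is aperiodic, any $p(k)+1$ consecutive
positions contain some $x_i$. Hence $x_1$ and $x_{i+1}-x_i$ are $O(h)$. The word
$e_i=\bd[x_i,x_{i+1}+k)$ is determined by its first $k+1$ letters, so there are
$O(1)$ different words $e_i$. Let $E$ be the set of those having no period
$\leq h/2$, and let $X=\{x_i:e_i\in E\}$. This is the set of all positions where a
word of $E$ occurs. Two occurrences of the same word of $E$ are more than $h/2$
apart.

Let $r_i$ be the rational number whose digits are $\bd[0,x_i+k)$, followed by the
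periodic continuation of $\bd[x_i,x_i+k)$ if this word has a period $\leq h/2$,
and by zeros otherwise. By the Fine--Wilf theorem, the continuation does not
depend on the period chosen. We have $r_{i+1}-r_i=c(x_i)b^{-x_i}$, where $c(x_i)$
depends only on $e_i$, lies in $[-1,1]$, and has denominator at most $b^{O(h)}$.
If $e_i\notin E$ then $c(x_i)=0$. Therefore
$$
\eta=r_1+\sum_{x\in X}c(x)b^{-x},
$$
and $X$ is infinite. Put $R=h+\max_{e\in E}|e|=O(h)$. We need two counts.

First, only $O(1)$ factors of length $R$ begin with a given $e\in E$. Indeed, all
of them but at most one occur at some position $x\geq h/2$. For $0\leq j\leq h/2$,
the factor of length $R+h$ at position $x-j$ contains exactly one occurrence of
$e$ at an offset $\leq h/2$. So it determines both $j$ and the original factor,
and the count is at most $1+2p(R+h)/h$.

Second, for each integer $L\geq h$, the differences $x'-x$ of consecutive elements
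of $X$ take $O(1)$ values in $[L,2L]$. Indeed, at most one such pair has $x<L$.
For the others and for $0\leq j<L$, consider the factor of length $3L+R$ at
position $x-j$. In it, $j$ is the last offset $<L$ where a word of $E$ occurs, and
$j+x'-x$ is the next one. So the count is at most $1+p(3L+R)/L$. By the first
count, the differences smaller than $h$ also take $O(1)$ values.

Now let $m_1=0$, and let $m_{i+1}$ be the least element of $X$ which is at least
$m_i+h$. Let $W_i$ be the sum of $c(x)b^{m_i-x}$ over $x\in X\cap[m_i,m_i+h)$, with
$r_1$ added when $i=1$. This sum has $O(1)$ terms. For $i\geq2$, both $W_i$ and the
offsets $x-m_i$ of its terms are determined by the factor of length $R$ at $m_i$.
The first count gives (S1). For $i\geq 2$ the step $m_{i+1}-m_i$ is one of these
offsets plus a difference of consecutive elements of $X$. The second count,
applied with $L=h,2h,4h,\ldots$, gives (S2).
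\end{proof}

Both theorems rest on the next statement.

\begin{prop}
\label{principal}
Let $\xi=[0;a_1,a_2,\ldots]$, and let a tower for $a_1a_2\cdots$ be given, with
scales $h_n$ and entries $t_n$. Let $\eta$ be an irrational number which is not a
Liouville number, and let
$$
\eta=\sum_{i\geq1}W_{n,i}\,b^{-m_{n,i}}
$$
be sparse expansions at the scales $h_n$, with a constant independent of $n$.
Suppose that $\eta$ is algebraic over $\QQ(\xi)$. Then there is a finite set of
triples $(G,N,N')$, with $G\in\ZZ[T_1,\ldots,T_{4r},Z]$ and $N<N'$, such that for
every large $n$ one of these triples satisfies
\begin{equation}
\label{root}
G(t_n,Z)\neq0\mbox{ in }\ZZ[Z]\quad\mbox{and}\quad
G\bigl(t_n,b^{\,m_{n,N'}-m_{n,N}}\bigr)=0 .
\end{equation}
\end{prop}

The proof takes the rest of this section. We keep the hypotheses of the
proposition, fix an arbitrary non-principal ultrafilter, and use the notation of
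Section \ref{field}. Let $t\in\Z^{4r}$ be the class of $(t_n)$, and put
$K_0=\QQ(t)$.

From now on $W_i\in\FF$ is the class of $(W_{n,i})_n$, and $m_i=(m_{n,i})_n$. The
terms of index $i\geq N$ in the $n$th expansion add up to $O(b^{-m_{n,N}})$. If
some $m_{n,N}/h_n$ tended to infinity we would get $\eta\in\FF$, contrary to
(\ref{notinF}). So each $m_i$ is an exponent, and
\begin{equation}
\label{etaseries}
\eta=\sum_{i\geq1}W_iz^{m_i}\quad\mbox{in }\Omega .
\end{equation}
By (S1), the $W_i$ take finitely many values, all in $\OO$. Let $\Gamma$ be the
monoid generated by the steps $m_{i+1}-m_i$. By (S2), an element
$\gamma\in\Gamma$ with $\wt\gamma\leq D$ is a sum of at most $CD$ steps, taken from
a set of at most $C\log(D+1)$ elements. Hence
\begin{equation}
\label{growth}
\log\#\{\gamma\in\Gamma:\wt\gamma\leq D\}=O(\log^2D)\quad\mbox{for }D\geq2.
\end{equation}

\subsection{The continued fraction as a power series}

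\begin{lemma}
\label{series}
There are $y_0\in K_0\cap\OO$, elements $y_1,\ldots,y_k\in K_0$ of positive
valuation, and $g\in\ZZ[[Y_1,\ldots,Y_k]]$ such that $\xi=y_0+g(y_1,\ldots,y_k)$ in
$\Omega$.
\end{lemma}

\begin{proof}
For each $n$, write $a_1a_2\cdots=U_{n,j(n,1)}U_{n,j(n,2)}\cdots$. For fixed $i$,
the index $j(n,i)$ has the same value $j(i)$ for almost all $n$. Let
$\left(\begin{smallmatrix}p'&p\\q'&q\end{smallmatrix}\right)$ be the class of
$(M(U_{n,j(i)}))_n$, and put
$$
u_i=p/q,\qquad \omega_i=q'/q,\qquad e_i=(p'q-pq')/q^2 .
$$
These elements of $K_0$ depend only on $j(i)$. We have $v(u_i)\geq0$. Also
$v(\omega_i)=0$ because the partial quotients are bounded, and $v(e_i)>0$ because
the blocks have length at least $h_n/C$.

Let $\xi_i\in\OO$ be the class of the sequence of continued fractions obtained by
deleting the first $i-1$ blocks. Then $\xi_1=\xi$ and
$$
\xi_i-u_i=\frac{e_i}{\omega_i}\Bigl(1-\frac1{1+\omega_i\xi_{i+1}}\Bigr).
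$$
The elements $1+\omega_i\xi_{i+1}$ and $s_i=1+\omega_iu_{i+1}$ are classes of
sequences in $[1,2]$, so they have valuation zero. Put $\delta_0=\xi-u_1$, and
$\delta_i=\omega_i(\xi_{i+1}-u_{i+1})/s_i$ for $i\geq1$. Then $v(\delta_i)>0$ and
$1+\omega_i\xi_{i+1}=s_i(1+\delta_i)$. It follows that
$$
\delta_{i-1}=f_i+\frac{f'_i}{1+\delta_i}\qquad(i\geq1),
$$
where $f_i$ and $f'_i$ belong to a finite set $\{y_1,\ldots,y_k\}$ of elements of
$K_0$ of positive valuation. The maps $x\mapsto f_i+f'_i/(1+x)$ are uniform
contractions of the maximal ideal of $\OO$. With the $y_j$ replaced by
indeterminates, they are also uniform contractions of the ideal
$(Y_1,\ldots,Y_k)$ of $\ZZ[[Y_1,\ldots,Y_k]]$. Their infinite composition defines
a series $g$ with $g(y_1,\ldots,y_k)=\delta_0$. Take $y_0=u_1$.
\end{proof}

\subsection{A derivation}
Let $K\subset\FF$ be the countable field generated over $K_0$ by the $W_i$ and the
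$z^\gamma$, $\gamma\in\Gamma$.

\begin{lemma}
\label{derivation}
There are a field $K'$ with $K\subset K'\subset\FF$ and a derivation $\partial$ of
$K'$, vanishing on $K_0$, with the following properties. Here
$\lambda(\gamma)=\partial z^\gamma/z^\gamma$.
\begin{enumerate}
\item[(a)] If $f\in K$ and $\partial f=0$, then $f$ is algebraic over $K_0$.
\item[(b)] $v(\partial^kW_i)\geq0$ and $v(\partial^kz^\gamma)\geq\wt\gamma$ for all
$k\geq0$, $i\geq1$ and $\gamma\in\Gamma$.
\item[(c)] There is $Q\in\Z\setminus\{0\}$ such that $QW_i$, $Q\partial W_i$ and
$Q\lambda(\gamma)$ lie in $\Z$ for all $i\geq1$ and $\gamma\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal family $\gamma_1,\gamma_2,\ldots$ of steps, finite or infinite,
which is linearly independent over $\QQ$ modulo constant sequences. The elements
$x_j=z^{\gamma_j}$ are algebraically independent over $\QQ$. Indeed, a relation
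would give, for almost all $n$, a vanishing sum $\sum_kc_kb^{-\ell_{n,k}}$ with
fixed nonzero rational coefficients, in which all differences
$\ell_{n,k}-\ell_{n,k'}$ with $k\neq k'$ tend to $\pm\infty$. But one term of such
a sum dominates the others.

The field $K_1=K_0(W_1,W_2,\ldots)$ is finitely generated over $\QQ$. The
transcendence degree of $K_1(x_1,\ldots,x_j)$ over $\QQ(x_1,\ldots,x_j)$ does not
increase with $j$, so it is constant from some $j_0$ on. Then the $x_j$ with
$j>j_0$ are algebraically independent over $K_2=K_1(x_1,\ldots,x_{j_0})$. Take a
transcendence basis of $K_2$ over $K_0$ and append these $x_j$. We obtain a
transcendence basis $u_1,u_2,\ldots$ of $K$ over $K_0$.

The sequences $(\lfloor h_n^\theta\rfloor)$, $\theta>0$, give uncountably many
elements of $\Z$ of valuation zero. One of them, $\tau$, is transcendental over
$K$. Let $K'=K(\tau)$, and let $\partial_0$ be the derivation of $K'$ which
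vanishes on $K_0(\tau)$ and satisfies $\partial_0u_i=\tau^iu_i$. For $f\in K$,
$$
\partial_0f=\sum_i\tau^iu_i\frac{\partial f}{\partial u_i}
$$
is a polynomial in $\tau$ with coefficients in $K$. It vanishes only if all the
partial derivatives do, that is, only if $f$ is algebraic over $K_0$.

The map $\lambda_0(\gamma)=\partial_0z^\gamma/z^\gamma$ is additive and vanishes on
constant exponents. So $\lambda_0(\Gamma)$ lies in the $\QQ$-span of
$\lambda_0(\gamma_1),\ldots,\lambda_0(\gamma_{j_0})$ and of the powers of $\tau$.

The field $K_2(\tau)$ is finitely generated and stable under $\partial_0$. Choose
finitely many generators, including the values of the $W_i$ and the
$\lambda_0(\gamma_j)$ with $j\leq j_0$, and invert a common denominator of their
derivatives. This gives a finitely generated $\QQ$-algebra stable under
$\partial_0$. If $f$ is one of its generators, $\partial_0^kf$ is a polynomial of
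degree $O(k+1)$ in the generators. Since $v(\tau)=0$ and $v$ is trivial on $\QQ$,
there is $C_0>0$ such that
$$
v(\partial_0^kW_i)\geq-C_0(k+1),\qquad
v(\partial_0^k\lambda_0(\gamma))\geq-C_0(k+1)
$$
for all $k$, $i$ and $\gamma\in\Gamma$.

The field $K_0$ contains nonzero elements of positive valuation. Choose
$\epsilon\in K_0\setminus\{0\}$ with $v(\epsilon)\geq2C_0$, and put
$\partial=\epsilon\partial_0$. Then (a) holds, and all the $\partial^kW_i$ and
$\partial^k\lambda(\gamma)$ lie in $\OO$. Since $\partial^kz^\gamma/z^\gamma$ is an
integer polynomial in $\lambda(\gamma)$ and its derivatives, (b) follows. Finally,
the elements $W_i$, $\partial W_i$ and $\lambda(\gamma)$ lie in a finitely generated
$\QQ[\tau]$-submodule of $\FF$, and $\QQ[\tau]\subset\Z$. This gives (c).
\end{proof}

\subsection{Differentiating the relation}
The derivation kills every term of the series of Lemma \ref{series}. We show that
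the termwise derivative of (\ref{etaseries}) vanishes too. As in \cite{AF1}, we
form a small linear combination of the powers of the relation and look at its
first nonzero Taylor coefficient. The field $K$ may have infinite transcendence
degree, so the dimension count has to rely on (\ref{growth}).

\begin{lemma}
\label{differentiate}
In $\Omega$ we have
$\displaystyle\sum_{i\geq1}\bigl(\partial W_i+W_i\lambda(m_i)\bigr)z^{m_i}=0$.
\end{lemma}

\begin{proof}
Choose $P\in\ZZ[X,Y]$ with $P(\xi,\eta)=0$ and
$\frac{\partial P}{\partial Y}(\xi,\eta)\neq0$. For a series in $\OO[[T]]$, let $v$
be the infimum of the valuations of its coefficients. This ring is complete for
$v$. The map
$$
\iota:K'\to\Omega[[T]],\qquad \iota(f)=\sum_{k\geq0}\frac{\partial^kf}{k!}\,T^k,
$$
is a ring homomorphism which fixes $K_0$. By Lemma \ref{derivation}(b), the series
$\hat\eta=\sum_i\iota(W_iz^{m_i})$ converges in $\OO[[T]]$. Its constant term is
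$\eta$. Thus $F=P(\xi,\hat\eta)\in\OO[[T]]$ has constant term zero, and its
coefficient of $T$ is $\frac{\partial P}{\partial Y}(\xi,\eta)$ times the sum in the
statement. It is enough to prove that $F=0$. Suppose instead that
$$
F=aT^e+\cdots,\qquad a\in\OO\setminus\{0\},\quad e\geq1.
$$

Let $y=(y_0,\ldots,y_{s-1})$ list the elements given by Lemma \ref{series},
followed by the values of the $W_i$. For real $D\geq2$ and $\Delta\geq1$, let
$V(D,\Delta)\subset K$ be the $\QQ$-span of the products $z^\gamma y^\nu$ with
$\gamma\in\Gamma$, $\wt\gamma\leq D$, $\nu\in\NN^s$ and $|\nu|\leq\Delta$. Let
$H(D,\Delta)$ be its dimension. There are $C_1,C_2\geq1$ such that
\begin{align}
v(f)&\leq D+C_1\Delta&&\mbox{for }f\in V(D,\Delta)\setminus\{0\},\label{H1}\\
\log H(D,\Delta)&\leq C_2\log^2D&&\mbox{for }\Delta\leq D,\label{H2}\\
H(D,k\Delta)&\leq k^sH(D,\Delta)&&\mbox{for all integers }k\geq1.\label{H3}
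\end{align}
For (\ref{H1}), let $Q_0\in\Z$ be a common denominator of the $y_j$ and let
$\gamma$ be the largest exponent used in $f$. Then
$Q_0^{\lfloor\Delta\rfloor}z^{-\gamma}f\in\Z$, and (\ref{liouville}) applies. The
bound (\ref{H2}) follows from (\ref{growth}).

For (\ref{H3}), order the pairs $(\gamma,\nu)$ with $\wt\gamma\leq D$ by $|\nu|$,
then lexicographically by $\nu$, then by $\gamma$. Call a pair {\em standard} if
$z^\gamma y^\nu$ is not a $\QQ$-linear combination of the products attached to
smaller pairs. Then $H(D,\Delta)$ is the number of standard pairs with
$|\nu|\leq\Delta$. Multiplication by $y_j$ respects the order, so a standard pair
remains standard when coordinates of $\nu$ are decreased. Hence the map
$(\gamma,\nu)\mapsto(\gamma,\lfloor\nu/k\rfloor)$ preserves standard pairs. It is
at most $k^s$-to-one, which proves (\ref{H3}).

Put $C_3=C_1+v(a)$. Choose $\varepsilon\in(0,1/2)$ so small that
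$\theta=1+C_3\varepsilon$ satisfies $\log\theta<1/(2C_2)$. Let
$D\geq1/\varepsilon$, and let $I$ be the ideal of the elements of $\OO[[T]]$ with
$v>\theta D$. There is $C_4\geq1$, independent of $D$, such that
\begin{equation}
\label{truncate}
\iota(f)F^j\in\iota\bigl(V(\theta D,C_4D)\bigr)+I
\quad\mbox{for }f\in V(D,\varepsilon D),\ 0\leq j\leq\varepsilon D .
\end{equation}
To see this, expand the left side as a convergent series of rational multiples of
elements $\iota(z^\gamma y^\nu)$, using Lemma \ref{series} and the definition of
$\hat\eta$. In each term, the degree in $y_0$ and in the $W_i$ is $O(D)$. The other
coordinates of $y$ are in $K_0$ and have positive valuation. So a term outside $I$
has degree $O(D)$ in them as well, and has $\wt\gamma\leq\theta D$.

We claim that
\begin{equation}
\label{count}
\varepsilon D\,H(D,\varepsilon D)\leq H(\theta D,C_4D).
\end{equation}
Otherwise, by (\ref{truncate}), there are $f_j\in V(D,\varepsilon D)$ for
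$0\leq j\leq\varepsilon D$, not all zero, with $\sum_j\iota(f_j)F^j\in I$. Let $l$
be the least index with $f_l\neq0$. The coefficient of $T^{el}$ in this sum is
$f_la^l$. By (\ref{H1}), its valuation is at most
$D+C_1\varepsilon D+v(a)\varepsilon D=\theta D$, which contradicts the definition
of $I$.

Write $H_*(D)=H(D,\varepsilon D)$. By (\ref{count}) and (\ref{H3}) with
$k=\lceil C_4/\varepsilon\rceil$, we have $H_*(\theta D)\geq cD\,H_*(D)$ for a
constant $c>0$ and all $D\geq1/\varepsilon$. Iterating this $N$ times and comparing
with (\ref{H2}), we get
$$
\tfrac12N^2\log\theta-O(N)\leq\log H_*(\theta^N/\varepsilon)
\leq C_2N^2\log^2\theta+O(N).
$$
For large $N$ this contradicts the choice of $\theta$.
\end{proof}

\subsection{Powers of the base}

\begin{lemma}
\label{algebraic}
There are $N<N'$ such that $z^{m_{N'}-m_N}$ is algebraic over $K_0$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{derivation}(a), $\lambda(m_{N'}-m_N)\neq0$ whenever
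$N<N'$. Let $Q$ be as in Lemma \ref{derivation}(c), and put $B=-v(Q)\geq0$ and
$D=4B+1$. Consider the additive group
$$
\Lambda=\Z+\{f\in\Omega:v(f)>D-2B\}.
$$
We claim that for every exponent $x$ with $\wt x$ large enough there is
$\mu_x\in\Z\setminus\{0\}$ such that
\begin{equation}
\label{approx}
v(\mu_x)\geq-2B\quad\mbox{and}\quad\mu_xz^{-x}\eta\in\Lambda .
\end{equation}

Let $J(x)$ be the finite set of indices $i$ with $m_i>x$ and $\wt{m_i-x}\leq D$.
Let $\mu$ be $Q^2$, or $Q^2\lambda(\gamma)$ with $\gamma\in\Gamma$, so that
$\mu\in\Z$ and $v(\mu)\geq-2B$. Multiply (\ref{etaseries}) by $\mu z^{-x}$. The
terms with $m_i\leq x$ are in $\Z$, and those with $\wt{m_i-x}>D$ have valuation
greater than $D-2B$. Hence
\begin{equation}
\label{window1}
\mu z^{-x}\eta-\mu\sum_{i\in J(x)}W_iz^{m_i-x}\in\Lambda .
\end{equation}
In the same way, Lemma \ref{differentiate} gives
\begin{equation}
\label{window2}
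Q^2\sum_{i\in J(x)}\bigl(\partial W_i+W_i\lambda(m_i)\bigr)z^{m_i-x}\in\Lambda .
\end{equation}
If $J(x)$ is empty, we can take $\mu_x=Q^2$.

Otherwise let $N$ be the least element of $J(x)$. Define the {\em type} of an index
$N$ as the set of pairs $(W_i,m_i-m_N)$ with $|\wt{m_i-m_N}|\leq D$. By (S1) and
(S2) there are finitely many types. So if $\wt x$ is large, some $N'>N$ has the
same type as $N$. Put $\gamma=m_{N'}-m_N$ and $x'=x+\gamma$. The pairs
$(W_i,m_i-x)$ with $i\in J(x)$ are then exactly the pairs $(W_i,m_i-x')$ with
$i\in J(x')$. Subtract (\ref{window2}) for $x$ from (\ref{window2}) for $x'$. Since
$\lambda$ is additive, we obtain
$$
Q^2\lambda(\gamma)\sum_{i\in J(x)}W_iz^{m_i-x}\in\Lambda .
$$
With (\ref{window1}), this proves (\ref{approx}) for $\mu_x=Q^2\lambda(\gamma)$.

Choose $\nu_x\in\Z$ with $v(\mu_xz^{-x}\eta-\nu_x)>D-2B$, and let $h$ be the
exponent $(h_n)$. The element $z^{-h}\mu_{x+h}\nu_x-\mu_x\nu_{x+h}$ of $\Z$ has
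valuation greater than $D-4B-1=0$. By (\ref{liouville}) it is zero. So
$\rho=z^x\nu_x/\mu_x\in\FF$ does not change when $x$ is replaced by $x+h$. On the
other hand $v(\eta-\rho)\geq\wt x$, because $v(\mu_x)\leq0$. Replacing $x$ by
$x+kh$ and letting $k\to\infty$, we get $\eta=\rho\in\FF$. This contradicts
(\ref{notinF}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{principal}]
By Lemma \ref{algebraic} there is a triple $(G,N,N')$ with $G(t,Z)\neq0$ and
$G(t,z^{m_N-m_{N'}})=0$. These are statements about integer sequences, so
(\ref{root}) holds for almost all $n$. Thus every non-principal ultrafilter
contains, for some triple, the set of those $n$ for which (\ref{root}) holds. If
no finite union of these sets were cofinite, their complements would all belong
to one non-principal ultrafilter. So some finite union is cofinite.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proofmain}

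The number $\xi$ has bounded partial quotients, so it is not a Liouville number.
The first assertion therefore follows from the second, by taking $\eta=\xi$.

Suppose that $\xi$ and $\eta$ are algebraically dependent. We may assume
$\eta\in(0,1)$. By (A), $\xi$ is transcendental, so $\eta$ is algebraic over
$\QQ(\xi)$. By Lemma \ref{sparse}, Proposition \ref{principal} applies to every
tower for $\ba$.

\subsection{Divisibility by a prime factor of the base}
Consider a tower such that $\rho h_n\leq h_{n+1}\leq Ch_n$ for some constants
$C,\rho>1$. Fix a prime $\pi$ dividing $b$, and a non-principal ultrafilter. The
formula
$$
w(x)=\lim\frac{\ord_\pi(x_n)}{h_n}
$$
on integer sequences defines a second valuation on $\FF$. It is trivial on $\QQ$
and non-negative on $\Z$. For $j\geq0$, let $\mathcal R_j\subset\Z$ be the
$\QQ$-algebra generated by the coordinates of the class of $(t_{n-j})_n$.

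In (\ref{root}), the power of $b$ divides the lowest nonzero coefficient of
$G(t_n,Z)$, and its exponent is at least a constant times $h_n$. This coefficient
is the value at $t_n$ of one of finitely many integer polynomials, so its absolute
value is at most $\exp(O(h_n))$. Applying this at the index $n-j$, we find
elements
\begin{equation}
\label{small}
f_j\in\mathcal R_j\quad\mbox{with}\quad0<w(f_j)\leq C'\rho^{-j},
\end{equation}
where $C'$ does not depend on $j$.

Say that a $\QQ$-subalgebra of $\FF$ {\em has gap} $\mu>0$ if all the values of $w$
on it lie in $\{0\}\cup[\mu,\infty]$. The algebra $\mathcal R_0$ has a gap, because
its ideal $\{w>0\}$ is finitely generated. So (\ref{small}) gives a contradiction
as soon as the tower has the following property:
\begin{equation}
\label{descent}
\mbox{if $\mathcal R_j$ has gap $\mu$, then $\mathcal R_{j+1}$ has gap $\mu$.}
\end{equation}

\begin{lemma}
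\label{gap}
Suppose that $\mathcal R$ has gap $\mu$, and let $x\in\FF$ satisfy $w(x)=0$. If
$x^{-1}\in\mathcal R$ or $x^2\in\mathcal R$, then $\mathcal R[x]$ has gap $\mu$.
\end{lemma}

\begin{proof}
In the first case every element has the form $fx^k$ with $f\in\mathcal R$, and
$w(fx^k)=w(f)$. In the second case, let $f,g\in\mathcal R$ with $w(f+gx)>0$. If
$w(g)>0$, then $w(f)>0$, and so $w(f+gx)\geq\mu$. If $w(g)=0$, then
$f-gx=(f+gx)-2gx$ has valuation zero, and $w(f+gx)=w(f^2-g^2x^2)\geq\mu$.
\end{proof}

\subsection{Linearly recurrent dendric words}
Let $h_n=2^n$, and take as blocks of level $n$ the return words to the prefix of
$\ba$ of length $2^n$. They have length $\asymp2^n$ and form a basis of the free
group on the alphabet. Each block of level $n+1$ is a concatenation of boundedly
many blocks of level $n$. So the passage from one basis to the next is given by one
of finitely many automorphisms of a free group. Inverting them, we see that $t_n$
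is the image of $t_{n+1}$ under one of finitely many integer polynomial maps.
Hence $\mathcal R_{j+1}\subset\mathcal R_j$, and (\ref{descent}) holds.

\subsection{Arnoux--Rauzy words}
With the notation of (\ref{directive}), let $U_{n,j}=\varphi_1\cdots\varphi_n(j)$.
Put $h_0=1$ and $h_{n+1}=h_n+|U_{n,i_{n+1}}|$. By induction, the numbers
$h_n-|U_{n,j}|$ are non-negative and their sum is $h_n-1$. So at most one block of
level $n$ has length $\leq h_n/2$. For $n\geq1$ the shortest block is $U_{n,i_n}$,
and therefore
\begin{equation}
\label{lengths}
h_n/2<|U_{n,j}|\leq h_n\quad\mbox{for }j\neq i_n .
\end{equation}
Consider a run $i_{n+1}=\cdots=i_{n+N}=i$ with $i\neq i_n$, and put $U=U_{n,i}$.
For $1\leq k\leq N$, the shortest block of level $n+k$ is $U$, and
$h_{n+k}\leq(k+2)|U|$.

If all runs have length at most $N$, the blocks of level $n$ have length at least
$h_n/(N+2)$. So they form a tower with $1+1/(N+2)\leq h_{n+1}/h_n\leq2$. The
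substitutions $L_i$ and $R_i$ are automorphisms of the free group, and
(\ref{descent}) follows as for dendric words.

If the runs are unbounded, we use instead the known argument by Mahler classes
(compare \cite{AB2,Bu2}). For a run as above, $\ba$ is a concatenation of copies of
$U$ and of other blocks of level $n$. The latter have length less than $2|U|$ by
(\ref{lengths}), and any two of them are separated by at least $N$ copies of $U$.
So $\ba$ has a prefix $U^sU'U^N$ with $|U'|<2|U|$. Considering separately
$s\geq\sqrt N$ and $s<\sqrt N$, we see that the Diophantine exponent of $\ba$ is
infinite. A prefix $V_0V^k$ of $\ba$ gives a quadratic number $[0;V_0,V,V,\ldots]$
of height at most $\exp(O(|V_0V|))$, at distance $O(2^{-|V_0V^k|})$ from $\xi$. Thus
$\xi$ is a $U$-number. But $\eta$ is an $S$- or $T$-number by (B), which contradicts
(C).

\subsection{The three automatic words}
Let $h_n=2^n$, and take as blocks of level $n$ the images of the letters under the
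$n$th power of the substitution, written with the chosen integers. Denote their
matrices by $A_n,B_n,\ldots$, in the order of the letters. For $n\geq1$ these have
determinant $1$ and trace greater than $2$. The identities below hold for $n\geq1$
and follow from the Cayley--Hamilton theorem.

\medskip

{\em The Thue--Morse word.} Here $A_{n+1}=A_nB_n$ and $B_{n+1}=B_nA_n$. Put
$x_n=\tr A_n=\tr B_n$ and $E_n=A_n+B_n-x_nI=A_n-B_n^{-1}$. Then
\begin{align*}
x_{n+2}-2&=x_n^2(x_{n+1}-2),& x_nE_n&=A_{n+1}+B_{n+1}-x_{n+1}I,\\
\det E_n&=2-x_{n+1},& E_nA_n&=B_{n+1}-I .
\end{align*}
If $\pi$ divides some $x_n$, then $x_m\equiv2\pmod{\pi^2}$ for all $m\geq n+2$. So
$\ord_\pi(x_n)$ is bounded, and $\ord_\pi(x_n-2)=O(n)$. All shifts of the sequences
$(x_n)$ and $(x_n-2)$ therefore have $w=0$.

Now $x_{n+1}$ and $x_{n+2}=\tr(A_{n+1}B_{n+1})$ are polynomials in $t_{n+1}$. The
identities show that $t_n$ is obtained from $t_{n+1}$ by ring operations, after
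inverting $x_{n+1}-2$, adjoining the square root $x_n$ of
$(x_{n+2}-2)/(x_{n+1}-2)$, and inverting $x_n$. Lemma \ref{gap} gives
(\ref{descent}).

\medskip

{\em The period-doubling word.} Here $A_{n+1}=A_nB_n$ and $B_{n+1}=A_n^2$. The
matrix $A_0B_0^{-1}$ is unipotent, and $A_{n+1}B_{n+1}^{-1}$ is conjugate to the
inverse of $A_nB_n^{-1}$. So $\tr(A_nB_n^{-1})=2$ for all $n$. With $x_n=\tr A_n$
and $y_n=\tr B_n$, we get
$$
x_{n+1}=x_ny_n-2,\qquad y_{n+1}=x_n^2-2 .
$$
If $\pi^2$ divides some $x_n$, then $x_m\equiv y_m\equiv2\pmod{\pi^2}$ for all
$m\geq n+2$. So $\ord_\pi(x_n)$ is bounded. Since $x_n^2=y_{n+1}+2$,
$A_n=(B_{n+1}+I)/x_n$ and $B_n=A_n^{-1}A_{n+1}$, Lemma \ref{gap} gives
(\ref{descent}).

\medskip

{\em The Baum--Sweet word.} Here $A_{n+1}=A_nB_n$, $B_{n+1}=C_nB_n$,
$C_{n+1}=B_nD_n$ and $D_{n+1}=D_n^2$. The traces $x_n=\tr D_n$ satisfy
$x_{n+1}=x_n^2-2$, so $\ord_\pi(x_n)$ is bounded as before. We have
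$D_n=(D_{n+1}+I)/x_n$, and then $B_n=C_{n+1}D_n^{-1}$, $C_n=B_{n+1}B_n^{-1}$ and
$A_n=A_{n+1}B_n^{-1}$. Again Lemma \ref{gap} gives (\ref{descent}).

\medskip

Every case leads to a contradiction, and Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{cobham}}
\label{proofcobham}

Suppose that $\xi$ and $\eta\in(0,1)$ are algebraically dependent. By (A), $\eta$
is algebraic over $\QQ(\xi)$, and by (B) it is not a Liouville number. Let $\sigma$
and $\zeta$ be the substitutions which generate the partial quotients of $\xi$ and
the base $b$ digits of $\eta$. The number $\theta=\log\alpha/\log\beta$ is
irrational.

The words $\sigma^n(c)$, after the letter-to-letter map is applied, form a tower
with $h_n=\lceil\alpha^n\rceil$. There is an integer polynomial map $\Phi$ such
that $t_{n+1}=\Phi(t_n)$. Put $k(n)=\lfloor n\theta\rfloor$. Cutting the digits of
$\eta$ along the words $\zeta^{k(n)}(c)$ gives a sparse expansion at scale $h_n$,
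with a constant independent of $n$. In this expansion
$m_{n,N'}-m_{n,N}=|\zeta^{k(n)}(u)|$, where the nonempty word $u$ depends only on
$N$ and $N'$. The vectors $e_k=(b^{|\zeta^k(c)|})_c$ satisfy $e_{k+1}=\Psi(e_k)$ for
a monomial map $\Psi$, and $b^{|\zeta^k(u)|}=\chi_u(e_k)$ for a monomial $\chi_u$.

We now combine recurrence with the Noetherian property, as is done in \cite{BGT}.
Fix a finitely additive, translation invariant probability $\nu$ defined on all
subsets of $\NN$. By Proposition \ref{principal}, there are $G$, $u$ and a set $S$
with $\nu(S)>0$ such that
\begin{equation}
\label{onS}
G(t_n,Z)\neq0\quad\mbox{and}\quad G\bigl(t_n,\chi_u(e_{k(n)})\bigr)=0
\qquad\mbox{for all }n\in S .
\end{equation}
Among the Zariski closed subsets $X$ of $\{(t,e):G(t,\chi_u(e))=0\}$ for which
$$
S_X=\{n\in S:(t_n,e_{k(n)})\in X\}
$$
has positive measure, choose a minimal one.

Take an integer $L\geq2/\nu(S_X)$, and positive integers $i_0,j_0$ with
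$0<j_0-i_0\theta<L^{-3}$. The measures of the $L$ sets $S_X-qi_0$, $0\leq q<L$, add
up to at least $2$. So two of them meet in a set of measure greater than $L^{-2}$.
This gives a multiple $(i,j)$ of $(i_0,j_0)$ such that
$$
0<j-i\theta<L^{-2}\quad\mbox{and}\quad\nu\bigl(S_X\cap(S_X-i)\bigr)>L^{-2}.
$$
We have $k(n+i)=k(n)+j$ unless the fractional part of $n\theta$ is less than
$j-i\theta$. By unique ergodicity of the rotation by $\theta$, these exceptions have
measure $j-i\theta$. Put $\Theta=\Phi^i\times\Psi^j$. For a set of $n\in S_X$ of
positive measure we thus have
$$
\Theta(t_n,e_{k(n)})=(t_{n+i},e_{k(n+i)})\in X .
$$
By minimality $X\cap\Theta^{-1}(X)=X$, that is, $\Theta(X)\subset X$.

Let $Y_n$ be the Zariski closure of $\{t_{n+qi}:q\geq0\}$. Since
$Y_{n+i}\subset Y_n$, there is $n_0$ such that $Y_{n+i}=Y_n$ for all $n\geq n_0$.
Fix $n\in S_X$ with $n\geq n_0$. The invariance of $X$ gives
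$$
G\bigl(t_{n+qi},\,b^{|\zeta^{k(n)+qj}(u)|}\bigr)=0\quad\mbox{for all }q\geq0 .
$$
The coefficients of $G(t_{n+qi},Z)$ are integers of absolute value at most
$\exp(O(\alpha^{qi}))$. The integer root above is at least $\exp(c\beta^{qj})$ for
some $c>0$, and $\beta^j>\alpha^i$. A nonzero integer root of a nonzero integer
polynomial divides its lowest nonzero coefficient. So $G(t_{n+qi},Z)$ is the zero
polynomial for all large $q$. The coefficients of $G$, as a polynomial in $Z$, then
vanish on $Y_{n+qi}=Y_n$ for large $q$, and in particular at $t_n$. This
contradicts (\ref{onS}) and proves the first assertion.

Finally, suppose that one irrational number has both expansions. It is
transcendental by (B), so its continued fraction is aperiodic. The first assertion
would make it algebraically independent of its own fractional part, which is
absurd. \qed

\begin{thebibliography}{BDD}

\bibitem[AB1]{AB1} B. Adamczewski, Y. Bugeaud, {\em On the complexity of algebraic
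numbers I. Expansions in integer bases}, Ann. of Math. 165 (2007), 547--565.

\bibitem[AB2]{AB2} B. Adamczewski, Y. Bugeaud, {\em Transcendence measures for
continued fractions involving repetitive or symmetric patterns}, J. Eur. Math.
Soc. 12 (2010), 883--914.

\bibitem[AB3]{AB3} B. Adamczewski, Y. Bugeaud, {\em Nombres r\'eels de
complexit\'e sous-lin\'eaire : mesures d'irrationalit\'e et de transcendance},
J. Reine Angew. Math. 658 (2011), 65--98.

\bibitem[AF1]{AF1} B. Adamczewski, C. Faverjon, {\em A new proof of Nishioka's
theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris 361 (2023);
arXiv:2210.14528.

\bibitem[AF2]{AF2} B. Adamczewski, C. Faverjon, {\em Mahler's method in several
variables and finite automata}, Ann. of Math., to appear; arXiv:2012.08283.

\bibitem[AS]{AS} J.-P. Allouche, J. Shallit, {\em Automatic sequences: theory,
applications, generalizations}, Cambridge University Press, 2003.

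\bibitem[BGT]{BGT} J. P. Bell, D. Ghioca, T. J. Tucker, {\em The dynamical
Mordell--Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. 53
(2015), 313--328.

\bibitem[BDD]{BDD} V. Berth\'e, C. De Felice, F. Dolce, J. Leroy, D. Perrin,
C. Reutenauer, G. Rindone, {\em Acyclic, connected and tree sets}, Monatsh. Math.
176 (2015), 521--550.

\bibitem[Bu1]{Bu1} Y. Bugeaud, {\em Approximation by algebraic numbers}, Cambridge
Tracts in Mathematics 160, Cambridge University Press, 2004.

\bibitem[Bu2]{Bu2} Y. Bugeaud, {\em Continued fractions with low complexity:
transcendence measures and quadratic approximation}, Compos. Math. 148 (2012),
718--750.

\bibitem[Bu3]{Bu3} Y. Bugeaud, {\em Automatic continued fractions are
transcendental or quadratic}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 1005--1022.

\bibitem[BK1]{BK1} Y. Bugeaud, D. H. Kim, {\em On the expansions of real numbers in
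two integer bases}, Ann. Inst. Fourier 67 (2017), 2225--2235.

\bibitem[BK2]{BK2} Y. Bugeaud, D. H. Kim, {\em On the $b$-ary expansions of
$\log(1+\frac1a)$ and $e$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017), 931--947.

\bibitem[Co]{Co} A. Cobham, {\em On the base-dependence of sets of numbers
recognizable by finite automata}, Math. Systems Theory 3 (1969), 186--192.

\bibitem[Du]{Du} F. Durand, {\em Cobham's theorem for substitutions}, J. Eur. Math.
Soc. 13 (2011), 1799--1814.

\bibitem[DHS]{DHS} F. Durand, B. Host, C. Skau, {\em Substitutional dynamical
systems, Bratteli diagrams and dimension groups}, Ergodic Theory Dynam. Systems 19
(1999), 953--993.

\bibitem[JP]{JP} J. Justin, G. Pirillo, {\em Episturmian words and episturmian
morphisms}, Theoret. Comput. Sci. 276 (2002), 281--313.

\bibitem[LR]{LR} A. H. Lightstone, A. Robinson, {\em Nonarchimedean fields and
asymptotic expansions}, North-Holland, 1975.

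\bibitem[Sh]{Sh} J. Shallit, {\em Simple continued fractions for some irrational
numbers}, J. Number Theory 11 (1979), 209--217.

\end{thebibliography}

\end{document}
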